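\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}

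\title{Cubic and quartic extensions with prescribed integral and Galois norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a positive proportion of $S_4$-quartic fields, ordered by discriminant, contain a unit of norm $-1$, and that a positive proportion have odd class number. More generally, let $n\in\{3,4\}$ and let $k$ be a number field whose $S$-class number is prime to $n$. We show that the norm map on $S$-units is surjective for a positive proportion of degree $n$ extensions of $k$ with Galois closure group $S_n$. For the same $n$, we also find the exact order of magnitude of the number of such extensions of $\Q$ for which given rational numbers are norms from the Galois closure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a number field and $\cA\subseteq k^\times$ a finitely generated subgroup. Frei, Loughran and Newton \cite{FLN} counted the abelian extensions of $k$ from which every element of $\cA$ is a norm. Monnet \cite{Mon} did the same for \emph{$S_n$-$n$-ics}, that is, degree $n$ extensions $K/k$ whose normal closure $\widetilde K$ has group $S_n$. For $n=3,4,5$ he showed that a positive proportion of them have $\cA\subseteq N_{K/k}K^\times$. The Hasse norm principle holds for these extensions, so the count reduces to a product of local masses.

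We study two stronger requirements, for which that reduction is unavailable. The first asks for the elements of $\cA$ to be norms of units, or of $S$-units. This is governed by a class group, and its simplest case is the negative Pell equation. The second asks for them to be norms from $\widetilde K$, which is the problem of \cite{FLN} for a non-abelian Galois group.

Extensions are always taken up to isomorphism and ordered by $\Nm(\disc(K/k))$. A \emph{positive proportion} means a set of positive lower density.

\subsection{Norms of units}

\begin{theorem}\label{thm-pell}
A positive proportion of totally real $S_4$-quartic fields contain a unit of norm $-1$. For another positive proportion, $-1$ is the norm of an element but not of a unit. Both statements also hold for the $S_4$-quartic fields with exactly two real places.
\end{theorem}

For quadratic fields, the corresponding theorem is due to Fouvry and Kl\"uners \cite{FK}, and Koymans and Pagano \cite{KP} found the exact density. There the proportions are taken inside the density zero set of fields from which $-1$ is a norm. The first half of Theorem~\ref{thm-pell} is a special case of our main result.

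\begin{theorem}\label{thm-units}
Let $n\in\{3,4\}$, and let $S$ be a finite set of places of $k$ containing the infinite ones. Suppose either that $\#\Cl(\co_{k,S})$ is prime to $n$, or that $n=3$ and $\sqrt{-3}\notin k$. Then a positive proportion of $S_n$-$n$-ics $K/k$ satisfy
$$
N_{K/k}\co_{K,S}^\times=\co_{k,S}^\times.
$$
This remains true if we prescribe $K\otimes_k k_v$ at finitely many places $v$, provided each prescribed algebra has $k_v$ as a factor when $v\in S$, and has an unramified field as a factor when $v\notin S$.
\end{theorem}

The hypothesis holds for every $S$ when $k=\Q$, and for every sufficiently large $S$ in general. Each $\cA$ lies in some $\co_{k,S}^\times$, so Theorem~\ref{thm-units} implies the positivity in \cite[Theorem~1.1]{Mon} for $n=3,4$.

\subsection{Class numbers of quartic fields}

Bhargava \cite{Bha} proved that a positive proportion of cubic fields have odd class number, and Bhargava and Varma \cite{BV} studied their narrow class groups. In higher degree, infinitely many fields with odd class number were found by Ho, Shankar and Varma \cite{HSV} and by Siad \cite{Siad}, in the thin families defined by binary forms and by monic polynomials. As far as we know, the following is the first result of this kind for a positive proportion of all fields of some degree greater than $3$.

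\begin{theorem}\label{thm-class}
The following two statements hold.
\begin{enumerate}
\item Suppose that $k$ has odd class number, and let $r\geq0$. For a positive proportion of $S_4$-quartics $K/k$, the $2$-rank of $\Cl(K)$ is exactly $r$.
\item In each of the three signatures, a positive proportion of $S_4$-quartic fields have odd class number. In the two signatures with a complex place, a positive proportion have odd narrow class number.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor-degree-d}
If $4\mid d$, then for large $X$ there are $\gg X$ number fields of degree $d$ with odd class number and absolute discriminant at most $X$.
\end{corollary}

The total number of fields of degree $d$ is conjectured to be $O(X)$, so this bound should be optimal.

\subsection{Norms from the Galois closure}

Write $\widetilde N_n(X;\cA)$ for the number of $S_n$-$n$-ics $K/\Q$ with $|\disc K|\leq X$ and $\cA\subseteq N_{\widetilde K/\Q}\widetilde K^\times$.

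\begin{theorem}\label{thm-galois}
Let $n\in\{3,4\}$, let $\cA\subseteq\Q^\times$ be finitely generated, and put $\delta=[\Q(\sqrt{\cA}):\Q]^{-1}$. Then, as $X\to\infty$,
$$
\widetilde N_n(X;\cA)\asymp X(\log X)^{\delta-1}.
$$
\end{theorem}

In particular, these fields form a positive proportion if and only if $\cA$ consists of squares. For the existence of non-abelian Galois extensions with prescribed norms, see Harpaz and Wittenberg \cite{HW}.

\subsection{Method}

A cubic or quartic extension with resolvent $R$ is given by a class $\xi$ in a Galois cohomology group $H^1(k,V_R)$. The class groups that concern us are small when $\xi$ generates a certain Selmer group. The mean size of that group is known, but it does not show that a positive proportion of the fields have this property, since they could be concentrated on a few resolvents with large Selmer groups. We therefore allow $\xi$ to ramify at one extra prime, taken from a large but fixed set. Duality and the mean value for the dual module show that the resulting fields are spread almost evenly over the resolvents (Lemma~\ref{lem-even}).

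Relations between the class groups of a field and of its resolvent go back to Gerth \cite{Ger} in the cubic case; see Kl\"uners \cite{Klu} for the quartic case. Alp\"oge, Bhargava and Shnidman \cite{ABS} built positive proportions of quartic fields from units of cubic fields, in order to study monogenicity. Changing a Selmer group at a single prime is a standard device, used for instance in \cite{KMR}. The lower bound in Theorem~\ref{thm-galois} uses a simple case of Shafarevich's shrinking argument \cite[\S9.6]{NSW}.

\begin{remark}
We do not prove that the proportions above converge, nor an asymptotic formula in Theorem~\ref{thm-galois}. The method needs a nontrivial abelian normal subgroup of $S_n$, so it gives nothing for $n\geq5$.
\end{remark}

\subsection{Index of notation}
\begin{enumerate}
\item $(n,\ell)$: either $(3,3)$ or $(4,2)$.
\item $K_v$: the algebra $K\otimes_k k_v$. A \emph{factor} of an \'etale algebra is one of its field factors.
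\item $\xi_v$: the restriction of a global class $\xi$ to $k_v$.
\item $H^1_{\mathrm{ur}}$: the classes that vanish on inertia, at a finite place.
\item $M^*$: the Cartier dual of a finite Galois module $M$.
\item The \emph{mean} of a function on a family of fields: the limit, as $X\to\infty$, of its average over those with $\Nm(\disc)\leq X$.
\end{enumerate}

\section{Resolvents and local conditions}

\subsection{Counting and duality}

For each place $v$, let $\Sigma_v$ be a set of degree $d$ \'etale algebras over $k_v$. The collection is \emph{acceptable} if, for almost all $v$, it contains every algebra of discriminant valuation at most $1$. Put
$$
m(\Sigma_v)=(1-\Nm(v)^{-1})\sum_{L\in\Sigma_v}\frac{\Nm(\disc(L/k_v))^{-1}}{\#\Aut(L/k_v)}
$$
for finite $v$, and $m(\Sigma_v)=\sum_L1/\#\Aut(L/k_v)$ for infinite $v$.

\begin{theorem}[{\cite[Theorem~2]{BSW}}]\label{thm-bsw}
Let $2\leq d\leq5$ and let $(\Sigma_v)$ be acceptable. Count the $S_d$-$d$-ics $K/k$ with $\Nm(\disc(K/k))\leq X$ and all $K_v\in\Sigma_v$, each with weight $1/\#\Aut(K/k)$. The total is
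$$
\Big(\tfrac12\operatorname*{Res}_{s=1}\zeta_k(s)\prod_v m(\Sigma_v)+o(1)\Big)X.
$$
\end{theorem}

A \emph{Selmer structure} on a finite Galois module $M$ consists of subgroups $\cM_v\subseteq H^1(k_v,M)$, equal to $H^1_{\mathrm{ur}}$ for almost all $v$. Its Selmer group $\Sel$ is the group of global classes lying in every $\cM_v$. The dual Selmer group $\Sel^*\subseteq H^1(k,M^*)$ is defined by the annihilators of the $\cM_v$ under the local Tate pairings. For finite $v\nmid\#M$, the unramified subgroups for $M$ and $M^*$ are exact annihilators of each other.

\begin{theorem}[Poitou--Tate, Greenberg--Wiles; {\cite[8.6.10, 8.7.9]{NSW}}]\label{thm-pt}
The image of $H^1(k,M)$ in $\bigoplus_vH^1(k_v,M)/\cM_v$ is the annihilator of $\Sel^*$. Moreover,
$$
\frac{\#\Sel}{\#\Sel^*}=\frac{\#H^0(k,M)}{\#H^0(k,M^*)}\prod_v\frac{\#\cM_v}{\#H^0(k_v,M)}.
$$
\end{theorem}

\subsection{Extensions as cohomology classes}

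Let $V$ be the $\F_\ell$-vector space with $n$ elements. Then $\mathrm{GL}(V)=S_{n-1}$ and $V\rtimes\mathrm{GL}(V)=S_n$. An \'etale algebra $R$ of degree $n-1$ over a field $F$ of characteristic zero therefore gives a Galois module $V_R$, whose set of nonzero elements is $\Hom_F(R,\overline F)$. We have $\Aut(V_R)=\Aut(R/F)$.

If $L/F$ is \'etale of degree $n$, then $Z=\Hom_F(L,\overline F)$ is canonically a torsor under such a module $V_R$. We call $R$ the \emph{resolvent} of $L$. Algebras with resolvent $R$ thus correspond to orbits of $\Aut(R/F)$ on $H^1(F,V_R)$. The algebra $L_\xi$ attached to a class $\xi$ has $\#H^0(F,V_R)\cdot\#\mathrm{Stab}(\xi)$ automorphisms. Hence, if $\Lambda$ is the orbit of $\xi$,
\begin{equation}\label{eq-aut}
\frac1{\#\Aut(L_\xi/F)}=\frac{\#\Lambda}{\#H^0(F,V_R)}\cdot\frac1{\#\Aut(R/F)}.
\end{equation}

We have $\xi=0$ if and only if $F$ is a factor of $L_\xi$. Over a $p$-adic field, $\xi$ is unramified if and only if inertia fixes a point of $Z$, that is, $L_\xi$ has an unramified factor. In that case $L_\xi$ and $F\times R$ become isomorphic over an unramified extension, so they have the same discriminant.

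Suppose that $R/k$ is an $S_{n-1}$-$(n-1)$-ic. A proper subgroup of $S_n$ surjecting onto $\mathrm{GL}(V)$ fixes a point, so every nonzero $\xi\in H^1(k,V_R)$ gives an $S_n$-$n$-ic. Each $S_n$-$n$-ic with resolvent $R$ comes from exactly $\ell-1=\#\Aut(R/k)$ classes.

\begin{lemma}\label{lem-mean}
Let $\Omega$ be a finite set of places containing the infinite ones. For $v\in\Omega$, fix an \'etale algebra $R_v/k_v$ of degree $n-1$ and an $\Aut(R_v/k_v)$-stable subset $\Lambda_v\subseteq H^1(k_v,V_{R_v})$. Let $R$ range over the $S_{n-1}$-$(n-1)$-ics with these completions. Then the number of nonzero $\xi\in H^1(k,V_R)$ that are unramified outside $\Omega$ and lie in each $\Lambda_v$ has mean
$$
\prod_{v\in\Omega}\frac{\#\Lambda_v}{\#H^0(k_v,V_{R_v})}.
$$
\end{lemma}
\begin{proof}
By additivity, assume that each $\Lambda_v$ is one orbit. We are then counting $S_n$-$n$-ics $K$ with given completions on $\Omega$ and an unramified factor at every other place. This collection is acceptable, since a transposition has a fixed point. The ratio of the discriminant norms of $K$ and $R$ is constant, and it cancels the discriminant factors in the masses at $\Omega$.

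Now divide the counts given by Theorem~\ref{thm-bsw} in degrees $n$ and $n-1$. By \eqref{eq-aut}, each $v\in\Omega$ contributes the stated factor. Each $v\notin\Omega$ contributes $1$, because $\#H^1_{\mathrm{ur}}=\#H^0$ for every finite module. The weight $1/\#\Aut(R/k)$ accounts for the $\ell-1$ classes belonging to each $K$.
\end{proof}

\section{Extensions that generate their Selmer group}

Call a prime $\q$ of $k$ \emph{auxiliary} if $\q\nmid6$ and $\Nm(\q)\equiv1\pmod\ell$. The \emph{standard resolvent} at such a prime is $k_\q^2$ if $n=3$. If $n=4$, it is the product of $k_\q$ with its unramified quadratic extension. For the associated module $V$ we have $V\cong V^*$, and the groups $H^0$, $H^1_{\mathrm{ur}}$ and $H^1/H^1_{\mathrm{ur}}$ all have order $\ell$.

A \emph{special} algebra at an auxiliary prime is one of the three ramified cyclic cubic extensions if $n=3$. If $n=4$, it is the product of the two ramified quadratic extensions. Special algebras have the standard resolvent. By \eqref{eq-aut}, the classes of a special algebra are the nonzero elements of a subgroup of order $\ell$.

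\begin{definition}
A degree $n$ \'etale algebra $L/k_v$ is \emph{admissible} in the following three cases. In each case we attach to $L$ a subgroup $\cM_v\subseteq H^1(k_v,V)$, where $V$ is the module of its resolvent.
\begin{enumerate}
\item The place $v$ is infinite and $k_v$ is a factor of $L$. Put $\cM_v=0$.
\item The place $v$ is finite and $L$ has an unramified factor. Put $\cM_v=H^1_{\mathrm{ur}}$.
\item The algebra $L$ is special. Let $\cM_v$ be generated by its class.
\end{enumerate}
An $S_n$-$n$-ic $K$, with class $\xi\in H^1(k,V_R)$, is \emph{$\q$-minimal} if $K_v$ is admissible for all $v\neq\q$, every prime above $\q$ has ramification index $\ell$, and
$$
\{\eta\in H^1(k,V_R):\eta_v\in\cM_v\text{ for all }v\neq\q\}=\F_\ell\,\xi.
$$
\end{definition}

\begin{theorem}\label{thm-minimal}
Fix admissible algebras $L_v$ at a finite set $\Omega$ of places, and an infinite set $\cP$ of auxiliary primes outside $\Omega$. If $n=3$, declare at most one special algebra at each $\q\in\cP$ to be forbidden. Then a positive proportion of $S_n$-$n$-ics $K/k$ have the following properties for some $\q\in\cP$:
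\begin{enumerate}
\item $K$ is $\q$-minimal, and $K_\q$ is not forbidden;
\item $K_v\cong L_v$ for $v\in\Omega$, and $K_v$ has an unramified factor for all finite $v\notin\Omega\cup\{\q\}$.
\end{enumerate}
\end{theorem}

By prescribing split algebras at further places, we may assume that $\Omega$ contains the infinite places and those above $6$. Let $\cP_0\subseteq\cP$ be finite and nonempty. Let $\cF$ be the family of $S_{n-1}$-$(n-1)$-ics $R$ such that $R_v$ is the resolvent of $L_v$ for $v\in\Omega$, and is standard for $v\in\cP_0$. If $n=3$, omit $k(\sqrt{-3})$, so that $V_R$ and $V_R^*$ have no invariants.

Let $\Lambda_v$ be the orbit of classes belonging to $L_v$, and put $\Lambda=\prod_{v\in\Omega}\Lambda_v$. For $R\in\cF$ and $\q\in\cP_0$, let $\nu_\q(R)$ count the classes $\xi\in H^1(k,V_R)$ that lie in $\Lambda$, are ramified at $\q$, and are unramified outside $\Omega\cup\{\q\}$. Let $\bar\nu(R)$ be the average of $\nu_\q(R)$ over $\q\in\cP_0$. The constants
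$$
c=\prod_{v\in\Omega}\frac1{\#H^0(k_v,V_R)},\qquad \nu=(\ell-1)\,c\,\#\Lambda,\qquad b=\prod_{v\in\Omega}\frac{\#H^1(k_v,V_R^*)}{\#H^0(k_v,V_R^*)}
$$
depend on neither $R$ nor $\cP_0$.

\begin{lemma}\label{lem-even}
The function $|\bar\nu(R)-\nu|$ on $\cF$ is bounded by a function whose mean is at most $\nu b\,(\#\cP_0)^{-1/2}$.
\end{lemma}
\begin{proof}
Give $V_R$ the Selmer structure that is zero on $\Omega$ and unramified elsewhere. Its dual Selmer group $B(R)$ consists of all classes of $H^1(k,V_R^*)$ unramified outside $\Omega$. Take $w\in\Lambda$ and $s\in H^1(k_\q,V_R)/H^1_{\mathrm{ur}}$. By both parts of Theorem~\ref{thm-pt} and orthogonality of characters, the number of classes that are unramified outside $\Omega\cup\{\q\}$ and have local data $(w,s)$ is
$$
c\sum_{\eta\in B(R)}\exp\big(2\pi i(\langle w,\eta\rangle+\langle s,\eta_\q\rangle)\big).
$$
Here the pairings take values in $\Q/\Z$. Summing over $w\in\Lambda$ and $s\neq0$ gives
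$$
\nu_\q(R)=c\sum_{\eta\in B(R)}t_\q(\eta)\sum_{w\in\Lambda}\exp(2\pi i\langle w,\eta\rangle),\qquad
t_\q(\eta)=\begin{cases}\ell-1&\text{if }\eta_\q=0,\\-1&\text{otherwise.}\end{cases}
$$
The term $\eta=0$ is $\nu$. Writing $\bar t$ for the average of $t_\q$ over $\cP_0$, we obtain
\begin{equation}\label{eq-error}
|\bar\nu(R)-\nu|\leq\frac{\nu}{\ell-1}\sum_{0\neq\eta\in B(R)}|\bar t(\eta)|.
\end{equation}

We have $V_R^*\cong V_{R^*}$, where $R^*=R$ if $n=4$, and $R^*$ is the quadratic twist of $R$ by $-3$ if $n=3$. The fields $R^*$ again form a family with prescribed completions on $\Omega\cup\cP_0$, apart from at most one omitted field. Since $\Omega$ contains the places above $3$, the discriminant norms of $R$ and $R^*$ have constant ratio. So Lemma~\ref{lem-mean} applies to the classes $\eta$.

For $J\subseteq\cP_0$, it shows that the number of nonzero $\eta\in B(R)$ with $\{\q\in\cP_0:\eta_\q=0\}=J$ has mean
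$$
b\,(1/\ell)^{\#J}(1-1/\ell)^{\#\cP_0-\#J}.
$$
Thus the sum in \eqref{eq-error} has mean $b\,\mathbb E|\bar t|$, where the $t_\q$ are now independent random variables with expectation $0$ and variance $\ell-1$. By Cauchy--Schwarz, $\mathbb E|\bar t|\leq\sqrt{(\ell-1)/\#\cP_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-minimal}]
For $R\in\cF$, let $\Sel(R)$ be the Selmer group given by the subgroups $\cM_v$ of the $L_v$ on $\Omega$, and by $H^1_{\mathrm{ur}}$ elsewhere. At each finite place the local subgroup has the same order as $H^0$. By Lemma~\ref{lem-mean}, the mean of $\#\Sel(R)-1$ is
$$
\prod_{v\mid\infty}\#H^0(k_v,V_R)^{-1}.
$$
This is at most $1$ if $n=3$. It is at most $1/2$ if $n=4$, since an involution of $\F_2^2$ fixes a nonzero vector. A nontrivial Selmer group has at least $\ell-1$ nonzero elements. In both cases, then, the subfamily $\cF_0$ on which $\Sel(R)=0$ has lower density at least $1/2$ in $\cF$.

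If $n=3$, a forbidden algebra accounts for two of the six ramified classes at $\q$. By Lemma~\ref{lem-mean}, its contribution to $\nu_\q(R)$ has mean $\nu/3$. Define $\nu'(R)$ like $\bar\nu(R)$ but without the forbidden classes, and set it to zero outside $\cF_0$. By Lemma~\ref{lem-even}, the averages of $\nu'$ over $\cF$ have lower limit at least
$$
\nu\big(\tfrac12-\tfrac13-b\,(\#\cP_0)^{-1/2}\big).
$$
Fix $\cP_0$ so large that this is positive. The fields $K$ counted by $\nu'$ have $\Nm\disc(K/k)\ll\Nm\disc(R/k)$, and each comes from at most $\ell-1$ classes. By Theorem~\ref{thm-bsw}, they form a positive proportion of $S_n$-$n$-ics.

It remains to check that they are $\q$-minimal. Inertia at $\q$ acts through a nontrivial cyclic group of translations, so all ramification indices there equal $\ell$. The classes lying in $\cM_v$ for all $v\neq\q$ form a group containing $\xi$. Since $\Sel(R)=0$, this group injects into $H^1(k_\q,V_R)/H^1_{\mathrm{ur}}$, which has order $\ell$.
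\end{proof}

We shall use minimality through the following module. For an $S_n$-$n$-ic $K$, put $Z=\Hom_k(K,\overline k)$. Let $P=\F_\ell^Z$, and let $Q$ be its quotient by the constant functions. As $\ell\mid n$, summing coordinates gives a map $Q\to\F_\ell$. Its fibre over $1$ has $\ell^{n-2}=n$ elements, namely the images of the basis vectors, so this fibre is $Z$. We obtain an exact sequence
\begin{equation}\label{eq-Q}
0\to V_R\to Q\to\F_\ell\to0
\end{equation}
whose connecting map sends $1$ to $\pm\xi$. For a class $\theta$ with values in $Q$, write $\chi_\theta$ for its image with values in $\F_\ell$.

\begin{lemma}\label{lem-vanish}
Let $K$ be $\q$-minimal, and let $\theta\in H^1(k,Q)$ have $\chi_\theta=0$. Suppose that $\theta_v=0$ whenever $v$ is infinite, or $v\neq\q$ and $K_v$ is special. Suppose also that $\theta_v$ is unramified at all other $v\neq\q$. Then $\theta=0$.
\end{lemma}
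\begin{proof}
The class $\theta$ comes from some $\eta\in H^1(k,V_R)$. On any closed subgroup of the Galois group, the kernel of $H^1(V_R)\to H^1(Q)$ is generated by the restriction of $\xi$. Apply this to the decomposition groups at the infinite and special places, and to the inertia groups at the others. It gives $\eta_v\in\cM_v$ for all $v\neq\q$. Hence $\eta\in\F_\ell\,\xi$, and $\theta=0$.
\end{proof}

\section{Norms of units}

\subsection{The class group of the norm one torus}

Let $K/k$ be an $S_n$-$n$-ic and let $T$ be its norm one torus. The Hasse norm principle holds for $K/k$ by Voskresenski\u{\i} \cite{Vos}. Equivalently, a locally trivial class in $H^1(k,T)=k^\times/N_{K/k}K^\times$ is trivial.

The character lattice of $T$ is $\Z^Z$ modulo the constants, so $T[\ell]^*=Q$. The inclusion of scalars $\mu_\ell\subseteq T[\ell]$ is dual to the map $Q\to\F_\ell$.

Let $W_v=T(k_v)$ for $v\in S$, and let $W_v$ be the group of norm one units of $K_v$ for $v\notin S$. The class group
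$$
C=T(\A_k)\Big/T(k)\prod_vW_v
$$
is finite \cite[Theorem~5.1]{PR}. Write $\kappa$ for the Kummer maps from points of $T$ to $H^1(T[\ell])$. By Lang's theorem, $\kappa(W_v)=H^1_{\mathrm{ur}}$ for almost all $v$. The groups $\kappa(W_v)$ therefore form a Selmer structure. Let $\mathcal L_v\subseteq H^1(k_v,Q)$ be their annihilators.

\begin{lemma}\label{lem-criterion}
Suppose that no nonzero $\theta\in H^1(k,Q)$ lies in every $\mathcal L_v$. Let $u\in\co_{k,S}^\times$ be a norm from $K_v$ for $v\in S$, and the norm of a unit of $K_v$ for $v\notin S$. Then $u\in N_{K/k}\co_{K,S}^\times$.
\end{lemma}
\begin{proof}
Let $t\in T(\A_k)$. By Theorem~\ref{thm-pt}, there are $z\in H^1(k,T[\ell])$ and $w_v\in W_v$ with $z_v=\kappa(t_v/w_v)$ for all $v$. The image of $z$ in $H^1(k,T)$ is locally trivial, hence trivial. So $z=\kappa(y)$ for some $y\in T(k)$. Then $t_v=yw_vs_v^\ell$, where $s_v\in T(k_v)$ is a unit for almost all $v$. Thus $C=C^\ell$, and $h=\#C$ is prime to $\ell$.

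Write $u=N(a)$, where $a$ is an id\`ele of $K$ that is a unit outside $S$. By the Hasse norm principle, also $u=N(x)$ with $x\in K^\times$. Since $x/a\in T(\A_k)$, we have $(x/a)^h\in y'\prod_vW_v$ for some $y'\in T(k)$. Then $x^h/y'$ is an $S$-unit of norm $u^h$. Finally, $u^n=N_{K/k}(u)$ and $\gcd(h,n)=1$.
\end{proof}

We identify characters of local Galois groups with characters of multiplicative groups, by class field theory.

\begin{lemma}\label{lem-local}
Let $\theta\in\mathcal L_v$.
\begin{enumerate}
\item If $v\in S$ and $k_v$ is a factor of $K_v$, then $\theta=0$.
\item If $v\notin S$ and $K_v$ has an unramified factor, then $\theta$ is unramified.
\item If $n=4$, $v\nmid2$ is finite, and a factor of $K_v$ has ramification index $2$, then $\chi_\theta$ is unramified.
\item If $n=3$ and $K_v$ is a field, then $\chi_\theta$ vanishes on $N K_v^\times$. Moreover, $\chi_\theta=0$ implies $\theta=0$.
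\end{enumerate}
\end{lemma}
\begin{proof}
If $K_v=k_v\times L$, then projection identifies $T$ with $\mathrm{Res}_{L/k_v}\mathbb G_m$. By Shapiro's lemma, $\theta$ is a character of $L^\times$, and its pairing with $\kappa(t)$ is evaluation at $t$. This proves (1), and it proves (2) when $k_v$ is a factor.

For (2) in general, choose a finite unramified extension $F/k_v$ over which $K_v$ acquires a factor of degree one. For $t\in T(F)$ we have
$$
\langle\operatorname{res}\theta,\kappa(t)\rangle_F=\langle\theta,\kappa(N_{F/k_v}t)\rangle_{k_v},
$$
and $N_{F/k_v}$ carries norm one units into $W_v$. So $\operatorname{res}\theta$ is unramified, and hence so is $\theta$.

Next, suppose that $a\in k_v^\times$ and $y\in K_v^\times$ satisfy $N(y)=a^{n/\ell}$. Then $a^{1/\ell}/y$ is an $\ell$th root of $a/y^\ell$ in $T(\overline{k_v})$. Hence $\kappa(a/y^\ell)$ is the image of the Kummer class of $a$ under $\mu_\ell\to T[\ell]$. In particular,
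$$
a/y^\ell\in W_v\quad\Longrightarrow\quad\chi_\theta(a)=0.
$$
In case (3), the square of any unit $a$ is the norm of a unit $y$, so $\chi_\theta(a)=0$. In case (4) we have $W_v=T(k_v)$, and we may take any $y$ with $a=N(y)$.

Finally, in case (4) the cokernel of $\kappa$ is $H^1(k_v,T)=k_v^\times/NK_v^\times$, and $H^1(k_v,\mu_3)$ maps onto it. So $\kappa(W_v)$ and the image of $H^1(k_v,\mu_3)$ generate $H^1(k_v,T[3])$. If $\chi_\theta=0$, then $\theta$ annihilates both.
\end{proof}

\subsection{Removing the characters of the base field}

Let $\cP$ be the set of auxiliary primes outside $S$ that split completely in
$$
k'=k\big(\mu_\ell,(\co_{k,S}^\times)^{1/\ell}\big).
$$
Suppose that $n=3$ and that special algebras $L_\p$ are given on a finite set $\Omega_0\subseteq\cP$. Let $Y\subseteq H^1(k,\F_3)$ be the group of characters that are trivial at $S$, unramified outside $\Omega_0$, and trivial on $NL_\p^\times$ for $\p\in\Omega_0$.

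\begin{lemma}\label{lem-Y}
Assume the hypothesis of Theorem~\ref{thm-units}, with $n=3$. Then $\Omega_0$ and the $L_\p$ can be chosen so that $Y=0$ and $\Omega_0$ avoids any given finite set.
\end{lemma}
\begin{proof}
If $3\nmid\#\Cl(\co_{k,S})$, take $\Omega_0=\varnothing$. Otherwise $\mu_3\not\subseteq k$, and it suffices to show that a nonzero $Y$ can be made smaller by adding one prime.

The dual Selmer group $Y^*\subseteq k^\times/k^{\times3}$ contains the image $U$ of $\co_{k,S}^\times$, because $S$-units are cubes at the primes of $\Omega_0$. We have $\#U=3^{\#S-1}$, while Theorem~\ref{thm-pt} gives $\#Y^*=3^{\#S-1}\#Y$. Choose $0\neq\chi_0\in Y$ and $a\in Y^*\setminus U$.

By Kummer theory, $a$ is not a cube in $k'$. The nontrivial element of $\Gal(k(\mu_3)/k)$ acts by inversion on $\Gal(k'/k(\mu_3))$. So $\Gal(k'/k)$ has no quotient of order $3$, and $\chi_0$ is nontrivial over $k'$. No group is a union of two proper subgroups. Chebotarev's theorem therefore gives infinitely many $\p\in\cP$ at which $a$ is a non-cube unit and $\chi_0$ is nontrivial.

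Add such a $\p$ to $\Omega_0$, with any special algebra, and let $\chi$ lie in the new group $Y$. Global reciprocity gives $\chi_\p(a)=0$, so $\chi$ is unramified at $\p$. It also vanishes on $NL_\p^\times$, which contains a uniformiser, so $\chi_\p=0$. The new group is thus contained in the old one and omits $\chi_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-units}]
Prescribe split algebras at any places of $S$ where none is given. If $n=3$, also prescribe the special algebras of Lemma~\ref{lem-Y}. If $n=4$, put $\Omega_0=\varnothing$. Let $\Omega$ be the set of all places with a prescribed algebra, and remove it from $\cP$.

Suppose that $n=3$ and $\q\in\cP$. Dropping the condition at $\q$ from the definition of $Y=0$ gives a group $Y_\q$ that injects into $\Hom(\co_{k_\q}^\times,\F_3)\cong\F_3$. If $Y_\q\neq0$, it cuts out a special algebra at $\q$, which we declare forbidden.

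Let $K$ be one of the $\q$-minimal extensions given by Theorem~\ref{thm-minimal}, and let $\theta\in H^1(k,Q)$ lie in every $\mathcal L_v$. By Lemma~\ref{lem-local}, $\chi_\theta$ is trivial at $S$ and unramified outside $\Omega_0\cup\{\q\}$. If $n=4$, it is also unramified at $\q$, so it vanishes because $\#\Cl(\co_{k,S})$ is odd. If $n=3$, it lies in $Y_\q$ and vanishes on $NK_\q^\times$, so it is zero because $K_\q$ is not forbidden. Lemma~\ref{lem-local}(4) now gives $\theta_\p=0$ for $\p\in\Omega_0$, and Lemma~\ref{lem-vanish} gives $\theta=0$.

Every $S$-unit meets the local hypotheses of Lemma~\ref{lem-criterion}. At $v\in S$, the algebra $K_v$ has $k_v$ as a factor. At $v\in\Omega_0\cup\{\q\}$, the $S$-unit is the $\ell$th power of a local unit, and the ramification index is $\ell$. At every other place, $K_v$ has an unramified factor. So the norm map on $S$-units is surjective.
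\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-pell}]
The first statement is Theorem~\ref{thm-units} for $k=\Q$ and $S=\{\infty\}$, with the signature prescribed.

For the second, prescribe the signature and $K_3=\Q_3(\sqrt3)\times\Q_3(\sqrt{-3})$, and require an unramified factor at every other prime. By Theorem~\ref{thm-bsw}, this gives a positive proportion. The two factors of $K_3$ have distinct norm groups of index $2$. So $-1$ is a norm everywhere locally, and hence globally. However, norms of units of $K_3$ are squares modulo $3$.
\end{proof}

\section{Class numbers of $S_4$-quartic extensions}

In this section $n=4$. Shapiro's lemma identifies $H^1(K,\F_2)$ with $H^1(k,P)$. A quadratic character $\psi$ of $K$ thus has an image $\theta\in H^1(k,Q)$, which vanishes if and only if $\psi$ is restricted from $k$. The same holds locally. If $\psi$ is unramified, or trivial, at all places above $v$, then so are $\theta_v$ and $\chi_{\theta,v}$. Restriction of quadratic characters from $k$ to $K$ is injective, because $K/k$ has no quadratic subextension.

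\begin{proof}[Proof of Theorem~\ref{thm-class}(1)]
The extension $k((\co_k^\times)^{1/2})/k$ is nontrivial, since $k$ contains only finitely many roots of unity. Let $\cP$ be the set of auxiliary primes having one fixed nontrivial Frobenius element in it. Prescribe the special algebra at $r$ primes $\p_1,\dots,\p_r\in\cP$, and any admissible algebras at infinity. Apply Theorem~\ref{thm-minimal} with the remaining primes of $\cP$, and let $K$ be one of the resulting $\q$-minimal extensions.

Let $\psi\in\Hom(\Cl(K),\F_2)$, with image $\theta$. Then $\chi_\theta$ is unramified everywhere, including at infinity, so it is zero. Write $K_{\p_i}=E_1\times E_2$. The quadratic character of $E_2/k_{\p_i}$ restricts trivially to $E_2$, and to the nontrivial unramified character on $E_1$. The same holds with the factors exchanged. So $\psi$ is locally a restriction at $\p_i$, and $\theta_{\p_i}=0$. By Lemma~\ref{lem-vanish}, $\psi$ is the restriction of a quadratic character $\chi$ of $k$.

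It remains to count the $\chi$ that become unramified over $K$. Put $D=\{\p_1,\dots,\p_r,\q\}$. Every place outside $D$ has an unramified extension to $K$, so $\chi$ must be unramified outside $D$, including at infinity. There is no condition on $D$, where $\chi$ is tame and all ramification indices of $K$ are $2$.

As $k$ has odd class number, these $\chi$ correspond to the characters of
$$
\prod_{\p\in D}\co_{k_\p}^\times/\co_{k_\p}^{\times2}\cong\F_2^{r+1}
$$
that vanish on the image of $\co_k^\times$. By the choice of $\cP$, that image is the diagonal line. Hence the $2$-rank is $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-class}(2)]
The totally real case was covered by the previous proof. For the other signatures we use the prime $2$ in place of $\q$.

Consider $S_3$-cubic fields $R$ of a fixed signature in which $2$ is inert, and write $V=V_R\cong V^*$. We have $H^0(\Q_2,V)=0$. Hence $H^1_{\mathrm{ur}}(\Q_2,V)=0$, and $\#H^1(\Q_2,V)=4$ by the local Euler characteristic formula. Let $A$ be the group of classes unramified at all odd primes, and consider
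$$
A\to H^1(\Q_2,V)\oplus H^1(\R,V).
$$
By Lemma~\ref{lem-mean}, the number of nonzero elements of the kernel has mean at most $1/2$. So the map is injective for a positive proportion of $R$, and we restrict to these. By Theorem~\ref{thm-pt}, its image is its own annihilator.

If $R$ is complex, then $H^1(\R,V)=0$ and $\#A=2$. Let $\xi$ be the generator; its quartic field has two real places. If $R$ is totally real, then $\#H^1(\R,V)=4=\#A$. The image of $A$ cannot be the first summand, whose annihilator is the second. Choose $\xi\in A$ with $\xi_\infty\neq0$, and with $\xi_2=0$ if that is possible; its quartic field is totally complex. In both cases,
\begin{equation}\label{eq-wild}
\{\eta\in A:\eta_2\in\F_2\,\xi_2,\ \eta_\infty\in\F_2\,\xi_\infty\}=\F_2\,\xi.
\end{equation}
The field $K$ of $\xi$ has $|\disc K|\ll|\disc R|$, so we obtain a positive proportion in each signature. If $\xi_2\neq0$, then $K_2$ is a quartic field with Galois closure group $A_4$. It then has no intermediate fields and is totally ramified.

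Let $\psi$ be a quadratic character of $K$ unramified at all finite places, with image $\theta$. Then $\chi_\theta$ is unramified at every prime, hence zero, and $\theta$ comes from some $\eta\in H^1(\Q,V)$. We argue as in Lemma~\ref{lem-vanish}.
\begin{itemize}
\item At odd primes, $\xi$ is unramified, so $\eta$ is too. Thus $\eta\in A$.
\item If $\xi_2=0$, then $\eta_2$ is unramified, hence zero. If $\xi_2\neq0$, then unramified characters of $K_2$ are restricted from $\Q_2$. So $\theta_2=0$ and $\eta_2\in\F_2\,\xi_2$.
\item At infinity, either $H^1(\R,V)=0$, or $K$ is totally complex and $\theta_\infty=0$. So $\eta_\infty\in\F_2\,\xi_\infty$.
\end{itemize}
By \eqref{eq-wild} we get $\theta=0$, so $\psi$ is the restriction of a character $\chi$ of $\Q$. This $\chi$ is unramified wherever $K$ has an unramified factor. If $\xi_2\neq0$, it is also unramified at $2$, since restriction from $\Q_2$ to $K_2$ is injective and maps unramified characters onto unramified characters. Hence $\chi=0$, and the narrow class number of $K$ is odd.
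\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-degree-d}]
Fields with odd class number exist in every odd degree \cite{HSV}. Suppose that $k$ has odd class number, and let $\pi\equiv1\pmod4$ be a totally positive prime element. Then $k(\sqrt\pi)/k$ is ramified at just one place, so $k(\sqrt\pi)$ has odd class number \cite[Theorem~10.4]{Was}. Hence some field $k$ of degree $d/4$ has odd class number.

Apply Theorem~\ref{thm-class}(1) to this field with $r=0$. A given field of degree $d$ arises from at most $d/4$ extensions of $k$.
\end{proof}

\section{Norms from the Galois closure}

In this section $k=\Q$. Let $\alpha_1,\dots,\alpha_g$ generate $\cA$. Let $S$ consist of $\infty$, $2$, $3$ and the primes at which some $\alpha_j$ is not a unit. Call a prime $p\notin S$ \emph{good} if it splits completely in $\Q(\sqrt\cA)$, and \emph{bad} otherwise. The good primes have density $\delta$.

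\subsection{The upper bound}

\begin{lemma}\label{lem-upper}
We have $\widetilde N_n(X;\cA)\ll X(\log X)^{\delta-1}$.
\end{lemma}
\begin{proof}
Suppose that $p\notin S$ divides $\disc K$ exactly once. The inertia group is generated by a transposition, whose centraliser in $S_n$ is abelian. The completions of $\widetilde K$ at $p$ are therefore abelian with ramification index $2$, and a unit that is a local norm must be a square. So for the fields being counted, no bad prime divides $\disc K$ exactly once.

We sieve the parametrising space of binary cubic forms or of pairs of ternary quadratic forms, which has dimension $d=4$ or $12$. The averaging method of \cite[\S5]{BST} and \cite[\S2]{Bha}, with the cusp estimates there, gives the following. Let $\mathcal S\subseteq\Z^d$ be invariant under integral changes of variable. Then the number of $S_n$-$n$-ics with $|\disc|\leq X$ whose maximal order is represented in $\mathcal S$ is
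\begin{equation}\label{eq-average}
\ll X^{1-\epsilon_0}+\int_{1\ll\lambda\ll X^{1/d}}\int_{s_i\gg1}\#\{x\in\mathcal S\cap\mathcal B(\lambda,s):x_1\neq0\}\prod_is_i^{-c_i}\,d^\times s\,d^\times\lambda.
\end{equation}
Here $\epsilon_0$ and the $c_i$ are positive constants. The set $\mathcal B(\lambda,s)$ is a box centred at the origin, of volume $\asymp\lambda^d$, whose sides are constant multiples of $\lambda$ times monomials in the $s_i^{\pm1}$. The side of the leading coefficient $x_1$ is the shortest, up to a constant factor.

The condition $x_1\neq0$ forces all sides to be $\gg1$, so the count in \eqref{eq-average} is always $\ll\lambda^d$. Fix a small $\epsilon>0$. The region where $\lambda<X^{1/(2d)}$ or some $s_i>X^\epsilon$ contributes $O(X^{1-\epsilon'})$ for some $\epsilon'>0$. On the remaining region, all sides exceed $X^\epsilon$.

For each bad $p$, we exclude the residues modulo $p$ of splitting type $(1^21)$ if $n=3$, and of types $(1^211)$ and $(1^22)$ if $n=4$. These have density $1/p+O(1/p^2)$; see \cite{BST,HCL3}. The bad primes form a Chebotarev set of density $1-\delta$. So the large sieve \cite[Chapter~12]{Ser}, applied to cubes of side $X^\epsilon$, bounds the count by $O(\lambda^d(\log X)^{\delta-1})$. Integrating proves the lemma.
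\end{proof}

\subsection{The lower bound}

For a finite Galois extension $F/\Q$, let $\mathfrak K(F)$ be the group of rational numbers that are norms everywhere locally, modulo global norms. We use Tate's surjection
\begin{equation}\label{eq-knot}
H_2(\Gal(F/\Q),\Z)\to\mathfrak K(F).
\end{equation}
For a Galois subfield $F'\subseteq F$, it is compatible with pushforward on $H_2$ and with the natural map $\mathfrak K(F)\to\mathfrak K(F')$. See \cite[\S11.4]{Tate} and \cite{Jeh}. Recall that $H_2(S_3,\Z)=0$ and $H_2(S_4,\Z)\cong\Z/2\Z$.

\begin{lemma}\label{lem-lower}
For large $X$, we have $\widetilde N_n(X;\cA)\gg X(\log X)^{\delta-1}$.
\end{lemma}
\begin{proof}
Choose disjoint finite sets $\cP_2,\cP_3$ of primes outside $S$ that split completely in $\Q(\mu_6,\cA^{1/6})$, with
$$
\#\cP_2>\#S+2g,\qquad\#\cP_3>\#S+\#\cP_2.
$$
Let $M$ be $8$ times the product of the primes in $S\cup\cP_2\cup\cP_3$. Consider the squarefree integers $D>1$ that are products of good primes and satisfy $D\equiv1\pmod M$.

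There are $\gg X(\log X)^{\delta-1}$ such $D\leq X$. To see this, detect the congruence with Dirichlet characters and apply the Selberg--Delange method \cite[Chapter~II.5]{Ten}. Each character that is trivial over $\Q(\sqrt\cA)$ contributes the same positive main term of this order. Every other character has mean zero on the good primes, and contributes a term of smaller order.

For each $D$ we construct a cubic and a quartic field of the required kind, with discriminant $O(D)$ and with $\Q(\sqrt D)$ as the quadratic subfield of the Galois closure. This will prove the lemma.

\emph{The cubic field.} Put $R=\Q(\sqrt D)$. On $V_R$, impose the zero condition on $S\cup\cP_2$, no condition on $\cP_3$, and the unramified condition elsewhere. By Theorem~\ref{thm-pt}, the Selmer group has dimension at least $\#\cP_3-\#S-\#\cP_2>0$. A nonzero class gives an $S_3$-cubic $R'$ of discriminant $O(D)$.

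The Galois closure of $R'$ splits completely on $S\cup\cP_2$. Its ramification index is $2$ at the primes dividing $D$, divides $3$ on $\cP_3$, and is $1$ elsewhere. In a local extension with ramification index $e$, the $e$th power of any unit of the base is a norm. Thus the elements of $\cA$ are norms everywhere locally. By \eqref{eq-knot} they are global norms. This settles $n=3$.

\emph{The quartic field.} On $V=V_{R'}$, impose the zero condition on $S$, no condition on $\cP_2$, and the unramified condition elsewhere. By Theorem~\ref{thm-pt}, the Selmer group has dimension $m\geq2(\#\cP_2-\#S)>4g$. Cocycles representing a basis $\xi_1,\dots,\xi_m$ define a homomorphism
$$
\Gal(\overline\Q/\Q)\to V^m\rtimes S_3.
$$
Let $G$ be its image and $F$ the field it cuts out. Then $F$ splits completely on $S$ and has ramification index at most $2$ on $\cP_2$. At other primes it has the same ramification index as the Galois closure of $R'$. So each $\alpha_j$ defines an element of $\mathfrak K(F)$, which we lift to $z_j\in H_2(G,\Z)$.

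For $a\in\F_2^m$, define a homomorphism
$$
f_a:G\to V\rtimes S_3=S_4,\qquad((v_i)_i,\gamma)\mapsto\Big(\sum_ia_iv_i,\gamma\Big).
$$
Choose a cocycle $\beta:S_4\times S_4\to\F_2$ inducing the isomorphism $H_2(S_4,\Z)\cong\F_2$. Every function $V\times V\to\F_2$ is a polynomial of degree at most $4$. So for fixed $\sigma,\tau\in G$, the value $\beta(f_a(\sigma),f_a(\tau))$ is a polynomial in $a$ of degree at most $4$.

Summing over a cycle representing $z_j$ shows that $(f_a)_*z_j\in\F_2$ is such a polynomial too. It vanishes at $a=0$, since $f_0$ factors through $S_3$. As $m>4g$, the Chevalley--Warning theorem gives $a\neq0$ with $(f_a)_*z_j=0$ for all $j$.

The nonzero class $\sum_ia_i\xi_i$ defines an $S_4$-quartic $K$ of discriminant $O(D)$, and $f_a$ is the restriction map $G\to\Gal(\widetilde K/\Q)$. By the compatibility of \eqref{eq-knot}, every $\alpha_j$ is trivial in $\mathfrak K(\widetilde K)$. In other words, $\cA\subseteq N_{\widetilde K/\Q}\widetilde K^\times$.
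\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-galois}]
Combine Lemmas~\ref{lem-upper} and \ref{lem-lower}.
\end{proof}

\end{document}
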